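\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newcommand\cX{{\mathcal X}}
\newcommand\cO{{\mathcal O}}
\newcommand\cB{{\mathcal B}}
\newcommand\cW{{\mathcal W}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\cK{{\mathcal K}}
\newcommand\cG{{\mathcal G}}
\newcommand\cC{{\mathcal C}}
\newcommand\bP{{\mathbb P}}
\newcommand\bA{{\mathbb A}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\PP{{\mathbf P}}
\newcommand\fA{{\mathfrak A}}
\newcommand\fQ{{\mathfrak Q}}
\newcommand\pD{{}^{\rm p}\!D}
\DeclareMathOperator\Sect{Sect}
\DeclareMathOperator*\holim{holim}
\DeclareMathOperator*\hocolim{hocolim}

\begin{document}
\title{\bf An acyclic Tsen theorem and\\ rationally connected fibrations
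in any characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the sections of a fibration over a curve, with smooth projective
separably rationally connected general fiber, form a space with the \'etale
cohomology of a point. The characteristic and the singular fibers are
arbitrary, and the order of the finite coefficient group may be divisible by
the characteristic. As an application, a smooth projective separably rationally
connected variety $X$ in characteristic $p$ has $H^i(X,\bZ/p)=0$ for all $i>0$.
\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field, $C$ a smooth connected projective
curve of genus $g$ over $k$, and $K=k(C)$. Let $\pi\colon\cX\to C$ be flat and
projective, with geometrically connected generic fiber $X$ of dimension $n$.
Campana, Peternell and Pukhlikov \cite{CPP} proved over $\mathbb C$ that $\pi$
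has a section when the general fiber is a Fano complete intersection in a
product of weighted projective spaces, or when $C=\bP^1$ and the general fiber
is a smooth Fano threefold. Existence is now known whenever $X$ is smooth and
separably rationally connected \cite{GHS,dJS}. So we turn to the next question.

\begin{problem}
Suppose that $X$ is smooth and separably rationally connected. Determine the
topology of the space of all sections of $\pi$.
\end{problem}

The rational sections of $\bA^n\times C\to C$ form the vector space $K^n$. Our
first result says that cohomology does not distinguish the general case from
this one. The second is an application to varieties over $k$.

\subsection{The acyclic Tsen theorem}

Parameter schemes are reduced, separated and of finite type over $k$, and their
fiber products carry the reduced structure. A {\it family of sections} over $S$
is a $C$-morphism $\sigma\colon U\to\cX$, where $U\subset S\times C$ is open and
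meets every fiber $\{s\}\times C$. Two families are identified if they agree on
a smaller open set of this kind. This defines a presheaf $\Sect(X)$, whose set
of $k$-points is $X(K)$. For $X'\subset X$ open, $\Sect(X')$ consists of the
families all of whose members are generically in $X'$. The cohomology of a
presheaf $F$ is defined by
$$
R\Gamma(F,\Lambda)=\holim_{S\to F}R\Gamma(S_{\text{\'et}},\Lambda).
$$

\begin{theorem}[the acyclic Tsen theorem]\label{main}
Let $X$ be smooth, projective and separably rationally connected over $K$, and
let $X'\subset X$ be a dense open subset. For every finite abelian group
$\Lambda$,
$$
H^0(\Sect(X'),\Lambda)=\Lambda,\qquad H^i(\Sect(X'),\Lambda)=0\quad(i>0).
$$
\end{theorem}

The existence of a section is the statement $H^0\ne0$. The theorem applies in
particular to the fibrations of \cite{CPP} with smooth, or quasi-smooth Fano,
general fiber:

\begin{corollary}
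In characteristic zero, the conclusion of Theorem \ref{main} holds when $X'$ is
the smooth locus of a log terminal Fano variety over $K$.
\end{corollary}

Indeed, a resolution of such a variety is rationally connected \cite{Zh}.

\subsection{Cohomology of rationally connected varieties}

\begin{theorem}\label{appl}
Let $X$ be a smooth projective separably rationally connected variety over $k$,
and let $i\ge1$.
\begin{enumerate}
\item[(a)] If $k$ has characteristic $p>0$, then $H^i(X,\bZ/p)=0$. Equivalently,
Frobenius is nilpotent on $H^i(X,\cO_X)$.
\item[(b)] For a prime $\ell$ invertible in $k$ there is a closed subset
$Y\subset X$ of dimension at most $i-1$ such that
$H^i(X,\bZ/\ell)\to H^i(Y,\bZ/\ell)$ is injective.
\end{enumerate}
\end{theorem}

The model for Theorem \ref{main} is Gaitsgory's theorem \cite{Gai} on rational
maps to varieties covered by open subsets of affine space, with its $\ell$-adic
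version for reductive groups by Gaitsgory and Lurie \cite{GL}. We use the
description of such spaces studied by Barlev \cite{Ba}. Those proofs depend on
coordinates in the target, which a rationally connected variety lacks.

Over $\mathbb C$, analytic gluing of rational curves has recently given
approximation theorems for sections \cite{DGX}, a stable form of the
Cohen--Jones--Segal conjecture for spheres \cite{St}, and results on one-cycles
\cite{HW}. Our interest is above all in positive characteristic, where that
method is unavailable. There, weak approximation has been announced by Starr and
Tian (see \cite{XX}). The cases $i=2,3$ of Theorem \ref{appl}(b) are due to Tian
and Xu \cite[Theorems 1.6 and 1.9]{TX}. The case $i=1$ of Theorem \ref{appl}(a)
is known (see \cite{Gou}), and its analogue with $\mathbb Q_p$-coefficients
follows from the work of Esnault \cite{Es}.

We take the existence of one section from \cite{GHS,dJS} and do not reprove it.
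We also do not treat non-abelian coverings of $\Sect(X')$. Thus we prove
acyclicity, and not the full triviality of the \'etale homotopy type.

\subsection{Plan of the proof}

We compare a family of sections $\sigma$ with a fixed section $\sigma_*$. The
pair $(\sigma,\sigma_*)$ is a map to $\cX$ from a split double cover of $C$, and
we let this cover move in a large linear system on $C\times\bP^1$.

\begin{itemize}
\item Members of the family can degenerate arbitrarily, also over the singular
fibers. In Section 2 we build a smooth model of $\cX$ along the family, in which
$\sigma$ is everywhere defined.

\item In Section 3 we prove a Lefschetz theorem. The covers containing a
horizontal line $C\times\{w\}$ are cut out by few ample equations. A cohomology
class evaluated on that line therefore extends to the whole linear system, after
a perverse truncation. Consequently it has the same value on the two sheets of a
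split cover, provided the pair of sections deforms with the cover.

\item In Section 4 we make the pair deform by attaching rational curves. These
can be chosen only locally on the parameter scheme. We allow a bounded number of
them to be missing, and the space of all choices is then highly connected.
\end{itemize}

Moving a cover of $C$ and smoothing combs are the basic ideas of \cite{GHS} and
\cite{Ko}. The model of Section 2 is a dilatation, related to the blow-up of a
graph used by Xu and Xu \cite{XX}.

\subsection{Results used}\label{tools}

By d\'evissage we take $\Lambda=\bZ/\ell$, where the prime $\ell$ may equal the
characteristic. Homotopy limits are taken in derived $\infty$-categories.

\medskip\noindent{\it Descent.} The $h$-topology is generated by open covers and
proper surjections. The functor $R\Gamma(-,\Lambda)$ satisfies descent for
$h$-hypercovers \cite[\S5]{De}; ours will be semi-simplicial. Every parameter
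scheme has an $h$-cover by smooth affine varieties \cite{dJ}.

\medskip\noindent{\it Perverse sheaves.} For a smooth variety $W$, the category
$D^b_c(W,\Lambda)$ has a $t$-structure in which $\cG\in\pD^{\le r}$ if and only
if $\dim\operatorname{Supp}\mathcal H^j\cG\le r-j$ for all $j$. It has these
properties.
\begin{enumerate}
\item[(P1)] $\Lambda_W\in\pD^{\ge\dim W}$.
\item[(P2)] Pull-back to $W\times\bP^1$ sends $\pD^{\ge r}$ into $\pD^{\ge r+1}$.
\item[(P3)] If $j\colon W'\to W$ is the inclusion of an affine open subset and
$\cG\in\pD^{\ge r}$, then $j_!j^*\cG\in\pD^{\ge r}$ and $H^q_c(W',\cG)=0$ for
$q<r$.
\end{enumerate}
For $\ell$ invertible see \cite[\S\S4.1, 4.2]{BBD}. For $\ell=p$ the
$t$-structure is due to Gabber \cite{Gab}, and the properties follow from the
Riemann--Hilbert correspondence \cite[\S11]{EK}. See also \cite[\S2]{Ca} and,
for the vanishing in (P3), \cite{BBLSZ}. If $\Delta\subset W$ is closed, then
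$\Lambda_\Delta\in\pD^{\le\dim\Delta}$. Hence
\begin{equation}\label{loc}
H^q_\Delta(W,\cG)=0\qquad\text{for }\cG\in\pD^{\ge r},\quad q<r-\dim\Delta .
\end{equation}

\noindent{\it Rational curves.} Let $W$ be smooth, projective and separably
rationally connected. On the scheme of very free maps
$\gamma\colon\bP^1\to W$, the morphisms
\begin{equation}\label{ev}
\gamma\mapsto(\gamma(0),\gamma(\infty))\in W\times W,\qquad
\gamma\mapsto\gamma'(0)\in TW
\end{equation}
are smooth, since $H^1(\gamma^*T_W(-2))=0$. The first is surjective by
\cite[IV.3.9]{Ko}. So is the second: its image is open, is stable under scaling,
and contains the zero section, as one sees by composing with $u\mapsto u^2$.

\section{A model adapted to a family of sections}

In Sections 2--4 we write $F=\Sect(X)$ and $F'=\Sect(X')$, and we fix a section
$\sigma_*\in X(K)$.

\subsection{Reduction to bounded families}

Given two families over $S$, the set of points at which they agree is closed.
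Its complement is the image in $S$ of an open subset of $S\times C$. For the
same reason the preimage of $F'$ in $S$ is open. In particular
$Z_1\times_FZ_2$ is a closed subscheme of $Z_1\times Z_2$ for any two families
$Z_1,Z_2$.

For a family $Z\to F$, let $F_Z\subset F$ consist of the families which lift to
$Z$ on an $h$-cover, and put $F'_Z=F_Z\cap F'$. Then $F$ is the filtered union
of the $F_Z$. We shall prove the following.

\begin{proposition}\label{finite}
For every family $Z$ and every $i\ge0$ there is a family $Z'$, with $F_{Z'}$
containing $F_Z$ and $\sigma_*$, such that:
\begin{enumerate}
\item[(i)] the restriction to $F_Z$ of any $\alpha\in H^i(F_{Z'},\Lambda)$ is
the pull-back of $\sigma_*^*\alpha\in H^i(\operatorname{Spec}k,\Lambda)$;
\item[(ii)] the map $H^i(F_{Z'},F'_{Z'};\Lambda)\to H^i(F_Z,F'_Z;\Lambda)$ is
zero.
\end{enumerate}
\end{proposition}

This implies Theorem \ref{main}. The inverse systems $H^i(F_Z,\sigma_*;\Lambda)$
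and $H^i(F_Z,F'_Z;\Lambda)$ are pro-zero, so all their derived limits vanish.
Thus $R\Gamma(F,\Lambda)=\Lambda$ and $R\Gamma(F,F';\Lambda)=0$.

\subsection{One chart for a whole family}

\begin{lemma}\label{general}
Let $\sigma$ be a family over $Z$. Let $O\subset X\times\bA^e_K$ be an open set
whose image in $X$ contains the $K$-point $\sigma_z$ for every $z\in Z(k)$. Then
there is $a\in K^e$ with $(\sigma_z,a)\in O$ for every $z\in Z(k)$.
\end{lemma}

\begin{proof}
Extend $O$ to an open subset of $\cX\times\bA^e_k$. Pick $z\in Z(k)$. For almost
all $c\in C(k)$ the family is defined at $(z,c)$, and
$(\sigma(z,c),a_c)\in O$ for some $a_c\in k^e$. Fix such $c$ and $a_c$. The
points of $Z$ with the same property form an open set. Remove it and repeat,
using a new point $c$. This process stops because $Z$ is noetherian. Take
$a\in K^e$ with value $a_c$ at each of the chosen points. For every $z$ the
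curve $c\mapsto(\sigma(z,c),a(c))$ meets $O$, so its generic point lies in $O$.
\end{proof}

\begin{lemma}\label{chart}
Let $X\subset\bP^M_K$ and let $Z$ be a family. There are an affine chart with
coordinates $x=(x_1,\dots,x_n)$, $y=(y_1,\dots,y_{M-n})$, and polynomials
$G=(G_1,\dots,G_{M-n})$ and $h$ in $K[x,y]$, such that
$$
X\cap\{h\ne0\}=\{G=0,\ h\ne0\},
$$
the matrix $\partial G/\partial y$ is invertible on this set, and this set
contains all members of $Z$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{general} to the choice of homogeneous coordinates and of $M-n$
forms of large degree vanishing on $X$. We may thus assume that all members of
$Z$ lie in the affine chart and that $\partial G/\partial y$ is invertible at
them. Near these points $\{G=0\}$ equals $X$. So they avoid the union of
$\{\det\partial G/\partial y=0\}$ with the closure of $\{G=0\}\setminus X$.
Apply Lemma \ref{general} again, to the choice of a polynomial $h$ of large
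degree vanishing on this union.
\end{proof}

We fix a dense open $C^\circ\subset C$ over which these data are defined and
have the same properties, and over which $\pi$ is smooth with separably
rationally connected fibers \cite[IV.3.11]{Ko}. We call $\cX\cap\{h\ne0\}$ over
$C^\circ$ {\it the chart}.

\subsection{The model}

Let $\sigma$ be a family over $S$ whose members lie generically in the chart.
Let $D\subset S\times C$ be a relative effective Cartier divisor such that
$\sigma$ maps $U=(S\times C)\setminus D$ into the chart. On $\bA^M\times U$ use
the coordinates
$$
\xi=x-x(\sigma),\qquad
\eta=\frac{\partial G}{\partial x}(\sigma)\,\xi+
\frac{\partial G}{\partial y}(\sigma)\,(y-y(\sigma)).
$$
Then
$$
G=\eta+G^{\ge2}(\xi,\eta),\qquad h/h(\sigma)=1+h^{\ge1}(\xi,\eta),
$$
where the superscripts give the order of vanishing at the origin, and the
coefficients lie in $\cO(U)$. Let $\epsilon$ be a local equation of $D$. We call
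$D$ {\it admissible} for $\sigma$ if $\epsilon$ times each coefficient of
$G^{\ge2}$ and $h^{\ge1}$ is regular and vanishes on the support of $D$.

Admissibility is preserved by base change and by enlarging $D$. Admissible
divisors exist locally on $S$. Indeed, the set where $\sigma$ is not a morphism
into the chart is closed and finite over $S$. Locally on $S$ it lies in a
relative Cartier divisor, and a large multiple of that divisor is admissible.

\begin{proposition}\label{model}
For admissible $D$ there is a smooth morphism $\cX_{\sigma,D}\to S\times C$,
equal to $U\times_C\cX$ over $U$, with the following properties.
\begin{enumerate}
\item[(a)] $\sigma$ extends to a section over $S\times C$. The differential $dx$
identifies the relative tangent bundle along this section with
$\cO(-D)^{\oplus n}$.
\item[(b)] $\cX_{\sigma,D}$ is locally closed in a projective bundle, whose
restriction to $U$ is $\bP^M\times U$.
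\item[(c)] The construction commutes with base change in $S$. For $D'\ge D$ the
identity off $D'$ extends to a morphism $\cX_{\sigma,D'}\to\cX_{\sigma,D}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Regard $(\xi',\eta')=(\xi,\eta)/\epsilon$ as fiber coordinates on the vector
bundle $\cO(-D)^{\oplus M}$. By admissibility, $G/\epsilon$ and $h/h(\sigma)$
are polynomials in $(\xi',\eta')$ with regular coefficients. Over the support of
$D$ they reduce to $\eta'$ and $1$. So
$$
\mathcal N=\{G/\epsilon=0,\ h/h(\sigma)\ne0\}
$$
is smooth over $S\times C$. Its fibers over the points of $D$ are $\bA^n$, and
over $U$ it is the chart. Let $\cX_{\sigma,D}$ be the union of $\mathcal N$ and
$U\times_C\cX$ in the projective completion of the bundle. It is closed in the
union of the open sets $\bP^M\times U$ and $\{h/h(\sigma)\ne0\}$. The zero
section extends $\sigma$, and the relative tangent bundle along it is spanned by
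the $\partial/\partial\xi'_\nu=\epsilon\,\partial/\partial x_\nu$. The morphism
in (c) is induced by $\cO(-D')\subset\cO(-D)$.
\end{proof}

\section{Double sections}

\subsection{The linear system}

Let $\fA\subset C$ be a finite set and $N=h^0(C,\cO(\fA))$. Let $\PP$ be the
projective space, of dimension $3N-1$, of binary forms
$$
P=f_0w_0^2+f_1w_0w_1+f_2w_1^2,\qquad f_j\in H^0(C,\cO(\fA))\subset K.
$$
Each $P$ defines a divisor $B_P\subset C\times\bP^1$. Let $\PP^\circ$ be the open
set where $f_1^2-4f_0f_2\ne0$. In every characteristic this means that
$B_P\to C$ is generically \'etale of degree two. The point $P_0=w_0w_1$ lies in
$\PP^\circ$.

A {\it family of double sections} over $S$ consists of a morphism
$P\colon S\to\PP^\circ$ and a $C$-morphism $B_P|_U\to\cX$. As before,
$U\subset S\times C$ is open, meets every fiber, and may be shrunk. These
families form a presheaf $F_2$ over $\PP^\circ$. The locus where two families
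with the same $P$ agree is again closed.

Put
$$
I=\{(P,w)\in\PP\times\bP^1\mid C\times\{w\}\subset B_P\},\qquad
I^\circ=I\cap(\PP^\circ\times\bP^1).
$$
Restriction to $C\times\{w\}$ defines $\rho\colon F_2\times_\PP I\to F$. On the
fiber of $F_2$ over $P_0$ this gives two maps $\rho_0,\rho_\infty$ to $F$, one
for each sheet.

\begin{lemma}\label{proper}
For a smooth scheme $Y\to F_2$ there is $\cZ\to F_2$, with $\cZ$ proper over
$\PP^\circ$, such that $\cZ\times_{F_2}Y\to Y$ is proper and surjective.
\end{lemma}

\begin{proof}
We may assume $Y$ irreducible. Choose a compactification $\overline Y$ over
$\PP^\circ$. The closure of the graph of the generic double section is a curve
in $\bP^1\times\cX$, so we get a rational map from $\overline Y$ to the Hilbert
scheme. Let $\cZ$ be the normalization of the closure of its graph. Let
$\Gamma\to\cZ$ be the resulting flat family of curves. It is reduced and maps to
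$B_\cZ$.

The open set $B^{\text{\'et}}\subset B_\cZ$ where $B_\cZ\to\cZ\times C$ is
\'etale is normal, and $\Gamma$ is proper and birational over it. Since the
fibers of $\Gamma\to\cZ$ are curves, only finitely many points in each fiber of
$B^{\text{\'et}}\to\cZ$ have infinite preimage in $\Gamma$. Away from these
points, $\Gamma\to B^{\text{\'et}}$ is an isomorphism by Zariski's main theorem.
So $\Gamma$ defines a family of double sections over $\cZ$. On the preimage of
$Y$ it agrees generically, hence everywhere, with the given family. This proves
surjectivity. Properness holds because $\cZ\times_{F_2}Y$ is closed in
$\cZ\times_\PP Y$.
\end{proof}

\subsection{The Lefschetz theorem}

\begin{proposition}\label{lefschetz}
Let $i,b\ge0$ and suppose $N>3b+i+1$. Let $(Y_\mu)$ be a finite diagram of
smooth schemes over $F_2$. Assume that each $Y_\mu\to\PP$ is a smooth morphism
to a linear subspace of codimension at most $3b$. Let $(S_\mu)\to(Y_\mu)$ be a
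morphism of diagrams with all $S_\mu$ lying over $P_0$.

Then there is a family $Z'$ such that $\rho_0$ and $\rho_\infty$ map all $S_\mu$
to $F_{Z'}$, and the two maps
$$
\rho_0^*,\ \rho_\infty^*\colon H^i(F_{Z'},\Lambda)\longrightarrow
H^i\bigl(\holim_\mu R\Gamma(S_\mu,\Lambda)\bigr)
$$
are equal.
\end{proposition}

\begin{proof}
{\it Step 1: a complex on $\PP$.} Apply Lemma \ref{proper} to $\coprod Y_\mu$.
Let $\cZ_\bullet$ be the \v Cech nerve of $\cZ\to F_2$. Its terms are proper over
$\PP^\circ$. Push forward $\Lambda$ from $\cZ_\bullet$ to $\PP^\circ$, take the
ordinary truncation $\tau_{\le i}$, and extend by zero. Call the result
$\cK\in D^b_c(\PP,\Lambda)$.

Write $f_\mu\colon Y_\mu\to\PP$. Descent along the proper surjections
$\cZ\times_{F_2}Y_\mu\to Y_\mu$ gives a morphism
$$
\cK\longrightarrow\mathcal A:=\holim_\mu Rf_{\mu*}\Lambda .
$$
Take $Z'=\cZ\times_\PP I$, mapped to $F$ by $\rho$, and let
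$\alpha\in H^i(F_{Z'},\Lambda)$. By proper base change, the pull-back of
$\alpha$ to $\cZ_\bullet\times_\PP I$ is a class
$$
\alpha_I\in H^i(I^\circ,\mathrm{pr}^*\cK),\qquad
\mathrm{pr}\colon\PP\times\bP^1\to\PP .
$$
For $w\in\{0,\infty\}$, its value at $(P_0,w)$ is an element
$\alpha_w\in H^i(\cK_{P_0})$. The composite
\begin{equation}\label{stalk}
\cK_{P_0}\longrightarrow\mathcal A_{P_0}\longrightarrow
\holim_\mu R\Gamma(S_\mu,\Lambda)
\end{equation}
sends $\alpha_w$ to $\rho_w^*\alpha$.

\smallskip\noindent{\it Step 2: truncation.} Put $r=3(N-b)-1$, and consider the
triangle of perverse truncation $\cK''\to\cK\to\cK'$, with
$\cK''\in\pD^{\le r-1}$ and $\cK'\in\pD^{\ge r}$. Consider a component of
$Y_\mu$, of relative dimension $e$ over its linear subspace. It has dimension at
least $r+e$. On it $f_\mu^*\cK''\in\pD^{\le r-1+e}$, by the condition on
supports. By (P1), the complex $R\mathrm{Hom}(f_\mu^*\cK'',\Lambda)$ lies in
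degrees $\ge1$. The same is then true of their homotopy limit
$R\mathrm{Hom}(\cK'',\mathcal A)$. Hence $\cK\to\mathcal A$ factors through
$\cK'$. By (\ref{stalk}) it suffices to show that $\alpha_0$ and
$\alpha_\infty$ have the same image in $H^i(\cK'_{P_0})$.

\smallskip\noindent{\it Step 3: extension.} Put $\cG=\mathrm{pr}^*\cK'$, which
lies in $\pD^{\ge r+1}$ by (P2). The subscheme $I$ is cut out by $N$ sections of
the ample bundle $\cO(1,2)$. So its complement
$j\colon\Omega\to\PP\times\bP^1$ is a union of $N$ affine open sets. The \v Cech
resolution of $j_!j^*\cG$ for this cover has $N$ terms, and (P3) gives
$$
j_!j^*\cG\in\pD^{\ge r+2-N},\qquad H^q_c(\Omega,\cG)=0\quad(q<r+2-N).
$$
It follows that $\cG|_I$, extended by zero, lies in $\pD^{\ge r+1-N}$.

A point $(P,w)$ of $\Delta=I\setminus I^\circ$ has $w$ as a double root of $P$.
So $\Delta$ is a $\bP^{N-1}$-bundle over $\bP^1$, of dimension $N$. By
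(\ref{loc}), $H^q_\Delta(I,\cG)=0$ for $q<r+1-2N$. Our hypothesis on $N$ says
that $i+1<r+1-2N$. Therefore both restriction maps
$$
H^i(\PP\times\bP^1,\cG)\longrightarrow H^i(I,\cG)\longrightarrow H^i(I^\circ,\cG)
$$
are surjective, and the image of $\alpha_I$ extends to $\PP\times\bP^1$.

Restricting the extension to $\{P_0\}\times\bP^1$ gives a class on $\bP^1$ with
coefficients in the constant complex $\cK'_{P_0}$. Its values at $0$ and
$\infty$ agree. These values are the images of $\alpha_0$ and $\alpha_\infty$.
\end{proof}

\section{Acyclicity of the space of sections}

We now prove Proposition \ref{finite}. Fix $Z$ and $i$. Choose a chart as in
Lemma \ref{chart} for $Z\sqcup\{\sigma_*\}$.

\subsection{The choices}

Choose an $h$-hypercover $S_\bullet\to F_Z$ by smooth affine schemes, and write
$\sigma$ for the family on each $S_d$. We can arrange that $S_0\times C$ carries
a divisor $D_0$ admissible for both $\sigma$ and $\sigma_*$. Let
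$D_d\subset S_d\times C$ be the sum of the pull-backs of $D_0$ under the $d+1$
vertex maps. It is admissible, and it contains the pull-back of $D_{d-1}$ under
every face map. From now on $d\le i+1$. Let $\delta$ bound the degrees of these
$D_d$ on fibers, and put
$$
b=\delta+i .
$$

Choose disjoint finite sets $\fA,\fQ\subset C^\circ$ of points at which
$\sigma_*$ lies in the chart, with
$$
N=h^0(\cO(\fA))>3b+i+1,\qquad
\fQ=\coprod_{1\le\nu\le n,\ w\in\{0,\infty\}}\fQ_{\nu,w},\qquad
|\fQ_{\nu,w}|=b+\delta+2g+i+1 .
$$
Put $J=\fA\cup\fQ$. Both maps in (\ref{ev}) are smooth and surjective. So for
each $j\in J$ there is an affine scheme $E_j$, \'etale and surjective over
$\cX_j\cap\{h\ne0\}$, carrying the following rational curves in the fiber
$\cX_j$. Here $e$ denotes the point of $\cX_j$ under a given point of $E_j$.

\begin{itemize}
\item If $j\in\fA$, a {\it bridge}: a very free curve $\gamma$ with
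$\gamma(0)=e$ and $\gamma(\infty)=\sigma_*(j)$.
\item If $j\in\fQ_{\nu,w}$, a pair of {\it teeth} $\gamma_0,\gamma_\infty$ with
$\gamma_0(0)=e$ and $\gamma_\infty(0)=\sigma_*(j)$. The tooth $\gamma_w$ is very
free with $\gamma_w'(0)=\partial/\partial x_\nu$, and the other tooth is
constant.
\end{itemize}

Let $V_{d,j}\to S_d$ be the pull-back of $E_j$ under $s\mapsto\sigma(s,j)$,
taken over the open set where $j\notin(D_d)_s$. These \'etale maps are
compatible with faces. Over any point of $S_d$, at most $\delta$ of the
$V_{d,j}$ have empty fiber.

Consider the three-element poset $0\leftarrow1\to2$. Its elements will mean that
the curves at $j$ are absent, attached, or attached and allowed to be smoothed.
Let $\Pi$ be the poset of functions $\lambda\colon J\to\{0,1,2\}$ which differ
from $2$ at no more than $b$ points. Define
$$
S_{d,\lambda}=\prod_{\lambda(j)\ne0}V_{d,j}\qquad\text{(product over $S_d$)}.
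$$
This is a finite diagram in $(d,\lambda)$. An arrow $1\to0$ forgets a factor,
and an arrow $1\to2$ acts as the identity. Let $S'_{d,\lambda}$ be the preimage
of $F'$.

\begin{lemma}\label{choices}
The following maps are injective:
\begin{align*}
H^i(F_Z,\Lambda)&\longrightarrow
H^i\bigl(\holim_{d,\lambda}R\Gamma(S_{d,\lambda},\Lambda)\bigr),\\
H^i(F_Z,F'_Z;\Lambda)&\longrightarrow
H^i\bigl(\holim_{d,\lambda}R\Gamma(S_{d,\lambda},S'_{d,\lambda};\Lambda)\bigr).
\end{align*}
\end{lemma}

\begin{proof}
Fix $d$, and write $p_\lambda\colon S_{d,\lambda}\to S_d$. Let $\mathcal M$ be
the cone of $\hocolim_\Pi p_{\lambda!}\Lambda\to\Lambda$. We claim that
$\mathcal M$ lies in cohomological degrees $\le-i-1$.

This can be checked on stalks, where the $V_{d,j}$ become finite sets $V_j$. The
homotopy colimit of $\mathrm{pt}\leftarrow V_j\to V_j$ is the cone $CV_j$, with
base $V_j$ at the vertex $2$. It is a point if $V_j$ is empty. Let
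$\Xi_a\subset\prod_jCV_j$ be the subspace where at most $a$ coordinates lie
outside the base. The homotopy colimit over $\Pi$ is $\Xi_b$, and the whole
product is contractible. The chain complex of $(\Xi_a,\Xi_{a-1})$ is
$$
\bigoplus_{J'\subset J,\ |J'|=a}\ \bigotimes_{j\in J'}C_*(CV_j,V_j)\otimes
\bigotimes_{j\notin J'}C_*(V_j).
$$
If $V_j\ne\emptyset$, then $H_0(CV_j,V_j)=0$. So this complex has homology only
in degrees $\ge a-\delta$. For $a>b$ these degrees are at least $i+1$, and the
claim follows.

Now let $\cG$ be a complex on $S_d$ in degrees $\ge0$. As $p_\lambda$ is
\'etale, the fiber of
$R\Gamma(S_d,\cG)\to\holim_\lambda R\Gamma(S_{d,\lambda},\cG)$ is
$R\mathrm{Hom}(\mathcal M,\cG)$, which lies in degrees $>i$. This bound survives
the homotopy limit over $d$. Apply it to $\cG=\Lambda$ and to the complex of
local cohomology of $\Lambda$ along the complement of the preimage of $F'$.
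Finally, by descent, the levels $d\le i+1$ of $S_\bullet$ compute $H^i$ of $F_Z$
and of $(F_Z,F'_Z)$.
\end{proof}

\subsection{The deformations}

For $\lambda\in\Pi$, let $A\subset A^+\subset\fA$ be the subsets where
$\lambda=2$ and where $\lambda\ne0$. Define $Q\subset Q^+\subset\fQ$ in the same
way. Let $\PP_A\subset\PP$ be the linear subspace of forms with coefficients in
$H^0(\cO(A))$. It contains $P_0$ and has codimension at most $3b$.

\begin{proposition}\label{deform}
There are a diagram $(Y_{d,\lambda})$ of smooth schemes over $F_2$ and a
morphism of diagrams $S_{d,\lambda}\to Y_{d,\lambda}$ such that:
\begin{enumerate}
\item[(a)] $Y_{d,\lambda}\to\PP$ is a smooth morphism to $\PP_A$;
\item[(b)] $S_{d,\lambda}$ lies over $P_0$, and on it $\rho_0=\sigma$ and
$\rho_\infty=\sigma_*$;
\item[(c)] in the fiber $Y^0_{d,\lambda}$ over $P_0$, the complement of
$\rho_0^{-1}(F')$ has codimension greater than $i$.
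\end{enumerate}
\end{proposition}

\begin{proof}
{\it Step 1: the spaces.} Fix $(d,\lambda)$ and write $D=D_d$. For $P\in\PP_A$,
let $B_P^+\subset C\times\bP^1$ be the zero divisor of $P$ regarded as a section
of $\cO(A^+)\boxtimes\cO(2)$. It agrees with $B_P$ away from $\fA$. For example,
$$
B^+_{P_0}=(C\times\{0\})\cup(C\times\{\infty\})\cup(A^+\times\bP^1).
$$

Fix a local coordinate $\zeta_q$ at each $q\in\fQ$. Blow up $C\times\bA^{Q^+}$
along the disjoint subschemes $\{q\}\times\{t_q=0\}$. Restrict the resulting
family to $\bA^Q$, by setting $t_q=0$ for $q\in Q^+\setminus Q$. Its fiber $C_t$
is $C$ with a line attached at each $q\in Q^+$ where $t_q=0$. Near the node the
family has equation $\zeta_qu_q=t_q$, where $u_q$ is the coordinate on the line.

Let $T$ be the scheme of the following data:
\begin{itemize}
\item $s\in S_d$ such that $D_s$ is disjoint from $A^+\cup Q^+$;
\item $P\in\PP_A\cap\PP^\circ$ such that $B_P^+\to C$ is \'etale over $Q^+$ and
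over $D_s$;
\item $t\in\bA^Q$;
\item a decomposition $B_P^+\times_CD_s=D^0\sqcup D^\infty$ into two parts, each
mapping isomorphically to $D_s$.
\end{itemize}
The last datum is a point of a Weil restriction, along the finite flat map
$D\to S_d$, of a finite \'etale scheme. So $T$ is \'etale over
$S_d\times\PP_A\times\bA^Q$.

The curves $\cB=B_P^+\times_CC_t$ form a flat projective family over $T$. Define
$\cW\to\cB$ by gluing the pull-back of $\cX_{\sigma,D}$ over
$\cB\setminus D^\infty$ to the pull-back of $\cX_{\sigma_*,D}$ over
$\cB\setminus D^0$. On the overlap both equal $\cB\times_C\cX$. The morphism
$\cW\to\cB$ is smooth. The projective bundles of Proposition \ref{model}(b) glue
in the same way, so it is also quasi-projective. Hence the sections of
$\cW\to\cB$ are represented by a scheme $\widetilde Y_{d,\lambda}$, separated
and locally of finite type over $T$. Each such section defines a double section
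of $\cX$.

\smallskip\noindent{\it Step 2: the diagram.} A face map acts by restricting the
decomposition to $D_{d-1}$ and composing with the morphisms of Proposition
\ref{model}(c). An arrow $1\to2$ keeps $A^+$ and $Q^+$, and acts by the
inclusion of parameter spaces. For an arrow $1\to0$ at $j$, the curve $\cB$
contains a line over $j$ (if $j\in\fA$) or two lines over $j$ (if $j\in\fQ$).
The arrow acts by deleting these lines and restricting the section to the
remaining curve. These operations commute, and none of them changes the double
section.

Define $S_{d,\lambda}\to\widetilde Y_{d,\lambda}$ as follows. Take $P=P_0$,
$t=0$ and $D^w=D\times\{w\}$. Use $\sigma$ on $C\times\{0\}$ and $\sigma_*$ on
$C\times\{\infty\}$, extended as in Proposition \ref{model}(a). Use the bridges
on the lines over $A^+$, and the teeth $\gamma_0,\gamma_\infty$ on the lines
over $Q^+$ attached to the corresponding sheets. This is a morphism of diagrams
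satisfying (b).

\smallskip\noindent{\it Step 3: smoothness.} Let $\varphi\colon\cB_0\to\cW$ be
the section given by a closed point of $S_{d,\lambda}$ over $s\in S_d$. Choose
distinct points $c_0,\dots,c_i\in C^\circ$ outside $D_s\cup J$, such that the
closure of $X\setminus X'$ in $\cX$ contains none of the fibers $\cX_{c_l}$. Put
$R=\sum c_l$, regard it as a divisor on the sheet $C\times\{0\}$, and set
$E=\varphi^*T_{\cW/\cB}(-R)$.

On a bridge, $E$ twisted down by the two nodes has no $H^1$. On a tooth, the
same holds with the one node. So restriction to the two sheets is an isomorphism
$$
H^1(\cB_0,E)\cong H^1(C,\cO(-D_s-R))^{\oplus n}\oplus H^1(C,\cO(-D_s))^{\oplus n}.
$$
The summands on the right are indexed by the pairs $(\nu,w)$.

We compute the obstruction to lifting the tangent vector
$\partial/\partial t_q$, for $q\in Q\cap\fQ_{\nu,w}$. Near the node over $q$ on
the sheet $0$, a local lifting is given in the \'etale coordinates $x$ by
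$$
x(\sigma(\zeta_q))+x(\gamma_0(u_q))-x(\gamma_0(0)).
$$
Away from the node, substitute $u_q=t_q/\zeta_q$. This lifting then differs from
$\sigma$ by $t_q\gamma_0'(0)/\zeta_q$ modulo $t_q^2$. The same computation
applies on the sheet $\infty$. So, up to sign, the obstruction is the class of
the principal part $1/\zeta_q$ in the summand $(\nu,w)$.

The set $Q_{\nu,w}=Q\cap\fQ_{\nu,w}$ has at least $\delta+2g+i+1$ points. Hence
$H^1(C,\cO(Q_{\nu,w}-D_s-R))=0$ and $H^1(C,\cO(Q_{\nu,w}-D_s))=0$. This says
that these principal parts span the summand $(\nu,w)$. Thus the obstructions of
the vectors $\partial/\partial t_q$, $q\in Q$, span $H^1(\cB_0,E)$.

They therefore also span the quotient $H^1(\cB_0,\varphi^*T_{\cW/\cB})$, which
is the obstruction space of $\widetilde Y_{d,\lambda}\to T$. These vectors are
tangent to the fibers of the smooth morphism $T\to S_d\times\PP_A$. So every
obstruction can be removed by changing $t$, and
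$\widetilde Y_{d,\lambda}\to S_d\times\PP_A$ is smooth at $\varphi$.

Over $P_0$, the group $H^1(\cB_0,E)$ is the obstruction space for deformations
with prescribed values at the $c_l$. The same argument shows that the evaluation
from the fiber over $P_0$ to $\prod_l\cX_{c_l}$ is smooth at $\varphi$. A
section outside $F'$ takes its value at each $c_l$ in the closure of
$X\setminus X'$. So near $\varphi$ such sections have codimension at least
$i+1$.

\smallskip\noindent{\it Step 4: shrinking.} By Step 3, the image of
$S_{d,\lambda}$ has a smooth open neighborhood of finite type satisfying (a) and
(c). Choose one for every $(d,\lambda)$. Let $Y_{d,\lambda}$ be the intersection
of the preimages of these neighborhoods under all the finitely many arrows
leaving $(d,\lambda)$, including the identity. These open sets form the required
diagram.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main}}

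Apply Proposition \ref{lefschetz} to the diagram of Proposition \ref{deform}.
Enlarge the resulting $Z'$ by adding $Z$, $\sigma_*$, and the families
$\rho_0\colon Y^0_{d,\lambda}\to F$.

For $\alpha\in H^i(F_{Z'},\Lambda)$, the classes $\sigma^*\alpha$ and
$\sigma_*^*\alpha$ have the same image in
$H^i(\holim R\Gamma(S_{d,\lambda},\Lambda))$. By Lemma \ref{choices} they agree
on $F_Z$. This is (i).

By (P1), (\ref{loc}) and Proposition \ref{deform}(c), each complex
$R\Gamma(Y^0_{d,\lambda},\rho_0^{-1}F';\Lambda)$ lies in degrees $>i$. So does
their homotopy limit. The map
$$
H^i(F_{Z'},F'_{Z'};\Lambda)\longrightarrow
H^i\bigl(\holim R\Gamma(S_{d,\lambda},S'_{d,\lambda};\Lambda)\bigr)
$$
factors through $H^i$ of that limit and is therefore zero. Lemma \ref{choices}
gives (ii). This proves Proposition \ref{finite}, and with it Theorem
\ref{main}. \qed

\section{Cohomology of rationally connected varieties}

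We prove Theorem \ref{appl}. Now $X$ is a variety over $k$, and $F$ is the space
of sections of $X\times\bP^1\to\bP^1$. Let $Z=X$ be the family of constant
sections. As $i\ge1$, Proposition \ref{finite}(i) gives a family $Z'$ such that
\begin{equation}\label{zero}
H^i(F_{Z'},\Lambda)\longrightarrow H^i(X,\Lambda)\quad\text{is zero.}
\end{equation}
Let $T_\bullet$ be the \v Cech nerve of a finite affine open cover of $X$.

\begin{lemma}\label{trees}
There are an $h$-hypercover $S_\bullet\to F_{Z'}$ by affine schemes, and a
semi-simplicial family $\varpi\colon\cC_\bullet\to S_\bullet$ of connected
projective nodal curves of genus zero, with a morphism
$\mathrm{ev}\colon\cC_\bullet\to X$. Moreover $S_\bullet$ contains $T_\bullet$
as a union of components, and over it $\cC_\bullet=T_\bullet\times\bP^1$, with
$\mathrm{ev}$ the projection to $X$.
\end{lemma}

\begin{proof}
We proceed by induction on $d$. We also require a morphism
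$\cC_d\to S_d\times\bP^1$ which has degree one on each fiber and is an
isomorphism over the generic points of $S_d$. On the open set where it is an
isomorphism, $\mathrm{ev}$ is to be the given family of sections.

Take an $h$-cover of the $d$-th matching object (of $Z'$, if $d=0$) by integral
schemes, and let $S$ be one of them. Form the fiber product, over
$S\times\bP^1$, of $S\times\bP^1\times X$ and of the pull-backs of $\cC_{d-1}$
under all faces. It is projective over $S$. The generic fiber $\bP^1_{k(S)}$
maps to it, by the given section and by the inclusions of the components of
degree one.

The stack of stable maps is proper \cite{AO}. So after replacing $S$ by an
alteration, this map extends to a stable map of genus zero over $S$. Replace $S$
by an affine open cover, and add $T_d$ with its trivial family. This defines
$S_d$, $\cC_d$ and the face maps. The simplicial identities and the
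compatibility with $\mathrm{ev}$ hold on a dense open subset of the reduced
scheme $\cC_d$, hence everywhere.
\end{proof}

The fibers of $\varpi$ are trees of rational curves. So we have a triangle
$$
\Lambda\longrightarrow R\varpi_*\Lambda\longrightarrow\cG[-2],\qquad
\cG=R^2\varpi_*\Lambda,
$$
on $S_\bullet$. For $\alpha\in H^i(X,\Lambda)$, let
$\kappa(\alpha)\in H^{i-2}(S_\bullet,\cG)$ be the image of
$\mathrm{ev}^*\alpha$.

{\it The map $\kappa$ is injective.} Suppose $\kappa(\alpha)=0$. Then
$\mathrm{ev}^*\alpha=\varpi^*\beta$ for some
$\beta\in H^i(S_\bullet,\Lambda)=H^i(F_{Z'},\Lambda)$. Restriction to
$T_\bullet\times\{0\}$ shows that $\alpha=\beta|_X$, and this is zero by
(\ref{zero}).

\medskip\noindent{\it Proof of (a).} For $\Lambda=\bZ/p$ a projective curve has
no $H^2$, by the Artin--Schreier sequence. So $\cG=0$, and $H^i(X,\bZ/p)=0$. The
same sequence identifies $H^i(X,\bZ/p)\otimes k$ with the part of
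$H^i(X,\cO_X)$ on which Frobenius is bijective. \qed

\medskip\noindent{\it Proof of (b).} We use Beilinson's lemma
\cite[Lemma 3.3]{Be} in the following form. Let $W$ be affine of dimension at
most $e$, let $\cG$ be a constructible $\bZ/\ell$-sheaf, and let $W_0\subset W$
be closed of dimension less than $e$. Then there is a closed $W'\supset W_0$, of
dimension less than $e$, with $H^q(W,W';\cG)=0$ for $q\ne e$.

Put $m=i-2$. We construct closed subsets $R_d\subset S_d$ by descending
induction on $d$, starting with $R_d=\emptyset$ for $d>m$. Apply the lemma
repeatedly, from $e=\dim S_d$ down to $e=m-d+1$. We obtain $R_d$ of dimension at
most $m-d$, containing the images of $R_{d+1}$ under all faces, with
$$
H^q(S_d,R_d;\cG)=0\qquad(q\le m-d).
$$
The spectral sequence of the semi-simplicial pair gives
$H^m(S_\bullet,R_\bullet;\cG)=0$. So $H^m(S_\bullet,\cG)$ injects into
$H^m(R_\bullet,\cG)$.

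Let $Y$ be the closure of $\mathrm{ev}(\varpi^{-1}(R_0))$. It has dimension at
most $i-1$. If $\alpha|_Y=0$, then $\kappa(\alpha)$ vanishes on $R_\bullet$, by
proper base change. Hence $\kappa(\alpha)=0$, and so $\alpha=0$. \qed

\end{document}
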